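\documentclass[11pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.3in, right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\RS}{\widehat{\mathbb{C}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}
\title{Unbounded derivatives along critical orbits of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\mathbb{C}(z)$ be a rational map of degree $d\ge 2$. We prove that the spherical derivatives of the iterates of $f$ are bounded at every critical value if and only if every critical orbit converges to an attracting or a parabolic cycle. In particular, $f$ is hyperbolic as soon as all its critical values have negative upper Lyapunov exponents; Levin, Przytycki and Shen obtained such a converse when a single critical point is involved. We also show that in Ma\~n\'e's theorem it suffices to consider the recurrent critical points with unbounded derivatives. Finally, if a recurrent Julia critical point is not in the closure of any other critical orbit, we bound the derivatives at infinitely many of its close returns from below by a constant depending only on its local degree.
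\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Equip the Riemann sphere $\RS$ with the metric $2|dz|/(1+|z|^2)$, and write $\sigma$ for the induced distance and $D(x,r)$ for the open disk of center $x$ and radius $r$. Diameters and norms $|Dg|$ of derivatives always refer to this metric.

Throughout, $f\in\mathbb{C}(z)$ is a rational map of degree $d\ge 2$, with Julia set $J(f)$, Fatou set $F(f)$ and critical set $\Crit(f)$. For $x\in\RS$, let $\omega(x)$ be the $\omega$-limit set of $x$ and put
$$O(x):=\overline{\{f^n(x):n\ge 1\}}.$$
A critical point $c$ is \emph{recurrent} if $c\in\omega(c)$. We say that $c$ has \emph{bounded derivatives} if
\begin{equation}\label{equ:bounded}
\sup_{n\ge 0}|Df^n(f(c))|<\infty,
\end{equation}
and that it has \emph{unbounded derivatives} otherwise. The \emph{upper Lyapunov exponent} of $f$ at $x$ is
$$\chi^+_f(x):=\limsup_{n\to\infty}\frac1n\log|Df^n(x)|\in[-\infty,\infty).$$

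By Marty's theorem, a point belongs to $F(f)$ exactly when the functions $|Df^n|$ are uniformly bounded on a neighborhood of it. A bound at the point alone is not enough, as parabolic and Cremer points show. The subject of this paper is what a bound at the critical values alone implies.

\subsection{Statement of main results}\label{sec:results}

Our first result determines the maps for which \eqref{equ:bounded} holds at all critical points.

\begin{theorem}\label{thm:main}
Let $f$ be a rational map of degree at least $2$. Then the following are equivalent.
\begin{enumerate}
\item Every critical point of $f$ has bounded derivatives.
\item Every critical orbit of $f$ converges to an attracting or a parabolic cycle.
\end{enumerate}
\end{theorem}

In (2), superattracting cycles count as attracting, and an orbit is allowed to land on its limit cycle. Recall that $f$ is \emph{hyperbolic} if all critical orbits converge to attracting cycles.

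\begin{corollary}\label{cor:hyp}
Let $f$ be a rational map of degree at least $2$. Then the following are equivalent.
\begin{enumerate}
\item The map $f$ is hyperbolic.
\item $\chi_f^+(v)<0$ for every critical value $v$.
\item $n^2|Df^n(v)|\to 0$ for every critical value $v$.
\end{enumerate}
\end{corollary}

The polynomial $z^2+1/4$ shows that in (3) it is not enough for $n^2|Df^n(v)|$ to be bounded. For maps with one Julia critical point, Theorem \ref{thm:main} takes the following form.

\begin{corollary}\label{cor:unique}
Suppose that $J(f)$ contains exactly one critical point $c$, and that the orbit of $c$ does not land on a parabolic cycle. Then
$$\limsup_{n\to\infty}|Df^n(f(c))|=\infty.$$
In particular, for $f(z)=z^d+\lambda$, the critical value $\lambda$ lies in $J(f)$ if and only if the sequence $|Df^n(\lambda)|$ is unbounded.
\end{corollary}

Here the upper limit cannot be replaced by a limit, and no rate of growth is valid for all maps, see Example \ref{ex:rate}.

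\medskip
When there are several Julia critical points, one of them can have bounded derivatives for a reason unrelated to parabolic cycles, see Example \ref{ex:cubic}. For the recurrent ones we have the following.

\begin{theorem}\label{thm:rec}
Let $f$ be a rational map of degree at least $2$ and let $c\in J(f)$ be a recurrent critical point. Then $c\in\omega(c')$ for some recurrent critical point $c'\in J(f)$, possibly equal to $c$, with unbounded derivatives.
\end{theorem}

This sharpens Ma\~n\'e's theorem \cite{Mane93}, which is the next statement with the words ``with unbounded derivatives'' deleted.

\begin{corollary}\label{cor:mane}
Let $\mathcal{A}$ be the set of recurrent critical points in $J(f)$ with unbounded derivatives. Then the following hold.
\begin{enumerate}
\item Suppose that $x\in J(f)$ is not a parabolic periodic point and that $x\notin\omega(c)$ for all $c\in\mathcal{A}$. Then for every $\varepsilon>0$ there is a disk $B$ centered at $x$ such that, for all $n\ge0$, each component of $f^{-n}(B)$ has diameter less than $\varepsilon$ and is mapped onto $B$ with degree at most $2^{2d-2}$.
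\item Each Cremer point, and each boundary component of a Siegel disk or a Herman ring, is contained in $\omega(c)$ for some $c\in\mathcal{A}$.
\end{enumerate}
\end{corollary}

If no other critical orbit comes arbitrarily close to $c$, Theorem \ref{thm:rec} has a quantitative version, whose constant does not depend on the map.

\begin{theorem}\label{thm:return}
For each $\ell\ge2$ there exists $\kappa=\kappa(\ell)>0$ with the following property. Let $c\in J(f)$ be a recurrent critical point of local degree $\ell$ of a rational map $f$, and suppose that $c\notin O(c')$ for every critical point $c'\neq c$. Then there are integers $q_j\to\infty$ such that $f^{q_j}(c)\to c$ and
$$|Df^{q_j}(f(c))|\ge\kappa.$$
Moreover, $f^{q_j-1}$ maps a neighborhood of $f(c)$ conformally onto the disk of center $f^{q_j}(c)$ and radius $\kappa\,\sigma(f^{q_j}(c),c)$.
\end{theorem}

Thus $|Df^{q_j-1}(f(c))|$ is at least a constant multiple of $\sigma(f^{q_j}(c),c)^{1-\ell}$. The assumption on the other critical points is automatic when $c$ is the only critical point in $J(f)$, see Lemma \ref{lem:facts}(3). So the theorem covers, for instance, all unicritical polynomials that have a Cremer point or are infinitely renormalizable, with no condition on the rotation number or the combinatorics.

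\subsection{Motivation and background}

Przytycki \cite{Przytycki93} proved that almost every point for an invariant probability measure on $J(f)$ has a nonnegative Lyapunov exponent. A critical value need not be typical for any such measure, so it requires a separate argument. For S-unimodal interval maps without periodic attractors, Nowicki and Sands \cite{Nowicki98} used universal real bounds to show that the lower exponent at the critical value is nonnegative.

In complex dynamics, the closest earlier work is that of Levin, Przytycki and Shen \cite{Levin16}. They proved that the lower exponent of $z^d+\lambda$ at $\lambda$ is nonnegative unless $\lambda$ lies in an attracting basin. They obtained the same conclusion for a critical value of a rational map whose orbit closure is disjoint from those of all other critical values. As they explain in \cite[Section 1.4]{Levin16}, these are converses, for a single critical point, to the fact that hyperbolicity forces negative exponents at all critical values. With several critical points, the lower exponent at an individual critical value can be $-\infty$ even though all finite cycles are repelling, see \cite[Section 1.2]{Levin16}. Weinstein \cite{Weinstein20} allows any number of singular values and obtains a stretched exponential lower bound, for orbits that keep away from them. Corollary \ref{cor:hyp} gives the converse, in terms of upper exponents, for arbitrary rational maps.

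All these complex lower bounds tend to $0$ with $n$. They therefore leave open whether the derivatives at a Julia critical value of $z^d+\lambda$ can be bounded, or even converge to $0$. The distinction appears in criteria for structural instability. For example, Makienko \cite{Makienko08} treats separately the derivatives that tend to infinity along a subsequence and those that stay comparable to a constant; see \cite{Cabrera17} and \cite{Makienko26} for later work in this direction. For a nonrecurrent critical point, Corollary \ref{cor:unique} is a consequence of Ma\~n\'e's theorem. In general it is, to our knowledge, new even for quadratic polynomials. Our results concern subsequences, so they do not contain the bounds for lower exponents in \cite{Levin16}.

\subsection{Brief overview of the proofs}

We pull back small disks and argue by induction on the number of steps, covering a disk by smaller ones to recover the inductive hypothesis. This scheme is due to Ma\~n\'e \cite{Mane93}; see also Carleson, Jones and Yoccoz \cite{Carleson94} and Shishikura and Tan \cite{Shishikura00}. In those proofs, nonrecurrence prevents a chain of small pullbacks from meeting the same critical point twice.

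We allow this to happen and study a shortest chain for which it does. All shorter chains have bounded degree. From this we deduce that a pullback of a disk is not much larger than a neighboring pullback of a smaller disk, see Proposition \ref{prop:compare}. This comparison is invariant under scaling, and it holds up to the boundary of the pullback. It produces a critical point $c$ and a return $f^q(c)$ whose distance to $c$ is controlled by the size of a pullback of bounded degree around $f^q(c)$, see Proposition \ref{prop:first}.

Next we cut the chain at its critical points and compare the derivatives at the critical values with ratios of diameters, see Proposition \ref{prop:ratio}. For tame nonarchimedean polynomials this comparison is an identity, which Nie \cite{Nie22} used to bound the derivatives at a unique Julia critical value from below. If the derivatives are bounded, we find a small $\rho$ such that $f^q$ maps $D(c,\rho)$ into a disk about $c$ of radius $O(\rho^2)$. As in \cite{Przytycki93} and \cite{Levin16}, the contradiction is that no disk around a Julia point is mapped into itself.

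\subsection*{Structure of the paper}
Section \ref{sec:back} collects standard facts and distortion estimates. Section \ref{sec:chain} studies chains of pullbacks, and Section \ref{sec:der} relates their diameters to derivatives. Theorems \ref{thm:main} and \ref{thm:rec} and their corollaries are proved in Section \ref{sec:proof1}, and Theorem \ref{thm:return} in Section \ref{sec:proof2}. Two examples are given in Section \ref{sec:ex}.

\section{Rational dynamics background}\label{sec:back}

\subsection{Basic dynamics}
Let $\Omega(f)$ be the finite set of parabolic periodic points of $f$. We use the following classical facts, for which we refer to \cite{Milnor06}. Statement (3) relies on Sullivan's theorem \cite{Sullivan85}.

\begin{lemma}\label{lem:facts}
The following hold.
\begin{enumerate}
\item If an open set $U$ meets $J(f)$, then $J(f)\subset f^n(U)$ for all large $n$.
\item If $D$ is a disk of radius at most $1$ and $f^q(D)\subset D$ for some $q\ge1$, then $D\subset F(f)$.
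\item Each $x\in F(f)$ lies in an attracting or a parabolic basin, or is eventually mapped into a Siegel disk or a Herman ring. Moreover, the sequence $|Df^n(x)|$ is bounded and $O(x)\cap J(f)\subset\Omega(f)$.
\item The boundary of a Siegel disk or a Herman ring is contained in $\bigcup_{c\in\Crit(f)}O(c)$.
\item The basin of a parabolic cycle contains a critical point. An orbit in $J(f)$ that converges to a parabolic cycle lands on it.
\end{enumerate}
\end{lemma}

A critical point $c\in J(f)$ is never periodic. It is recurrent if and only if $c\in O(c)$, and in that case $O(c)=\omega(c)$.

\begin{lemma}\label{lem:nocollapse}
For every $t>0$,
$$\inf\{\diam f^n(D(z,t)):z\in J(f),\ n\ge0\}>0.$$
\end{lemma}
\begin{proof}
Cover $J(f)$ by finitely many disks $D_i$ of radius $t/2$ centered in $J(f)$. Each $D(z,t)$ with $z\in J(f)$ contains one of them. For each $i$, the number $\diam f^n(D_i)$ is positive for all $n$, and it is at least $\diam J(f)$ for large $n$ by Lemma \ref{lem:facts}(1).
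\end{proof}

We fix two constants for the rest of the paper. Let $L\ge1$ be such that $|Df|\le L$ on $\RS$ and
\begin{equation}\label{equ:square}
\sigma(f(z),f(c))\le L\,\sigma(z,c)^2\quad\text{for all }z\in\RS\text{ and }c\in\Crit(f).
\end{equation}
Let $0<\delta\le1/2$ be smaller than $\diam J(f)$ and than the distance between any two distinct critical values of $f$.

\begin{lemma}\label{lem:onestep}
Let $W'$ be a simply connected domain with $\diam W'<\delta$, and let $W$ be a component of $f^{-1}(W')$. Then $W$ is simply connected and contains at most one critical point. The degree of $f:W\to W'$ is $\deg_cf$ if $W$ contains the critical point $c$, and is $1$ if it contains none.
\end{lemma}
\begin{proof}
The domain $W'$ is a conformal disk containing at most one critical value, and every connected finite covering of a punctured disk is equivalent to $z\mapsto z^k$.
\end{proof}

\subsection{Distortion estimates}
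We first record spherical forms of the Schwarz lemma and of the Koebe growth theorem.

\begin{lemma}\label{lem:schwarz}
Let $0<\rho,R\le1$, and let $g$ be a holomorphic map from $D(z,\rho)$ into $D(g(z),R)$.
\begin{enumerate}
\item For $w\in D(z,\rho)$ we have $\sigma(g(w),g(z))\le 2R\,\sigma(w,z)/\rho$. In particular, $|Dg(z)|\le2R/\rho$.
\item If $g$ is injective and $\sigma(w,z)\le\rho/2$, then $\sigma(g(w),g(z))\le8|Dg(z)|\,\sigma(w,z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
After two rotations, $z=g(z)=0$. The two disks then have Euclidean radii $\tan(\rho/2)$ and $\tan(R/2)\le R$, and $|Dg(0)|=|g'(0)|$. We have $\sigma(g(w),0)\le2|g(w)|$ and $|w|\le\sigma(w,0)$. Convexity of the tangent gives $|w|/\tan(\rho/2)\le\sigma(w,0)/\rho$. Now (1) follows from the Schwarz lemma, and (2) from the Koebe bound $|g(w)|\le4|g'(0)||w|$.
\end{proof}

The next lemma is a version of the well-known distortion estimates for maps of bounded degree, compare \cite{Carleson94} and \cite[Lemma 2.1]{Przytycki98}. For $N\ge1$, set
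$$\theta=\theta(N):=\tfrac12e^{-8\pi^2N}.$$

\begin{lemma}\label{lem:degree}
Let $U$ be a simply connected domain and let $g:U\to D(y,2r)$ be a proper holomorphic map of degree at most $N$, where $2r\le1$. Let $V$ be a component of $g^{-1}(D(y,r))$, and let
$$0<u\le\min\{\diam V,\ \diam(\RS\setminus U)\}.$$
Then $D(z,\theta u)\subset U$ for every $z\in V$.
\end{lemma}
\begin{proof}
Put $t:=\sigma(z,\RS\setminus U)$. We may assume that $t<u/2$. For $t<\rho<u/2$, the circle $S_\rho:=\partial D(z,\rho)$ meets both $V$ and $\RS\setminus U$, because these sets are connected, meet $D(z,\rho)$, and have diameter at least $u$. Hence some arc of $S_\rho\cap U$ starts in $V$ and tends to $\partial U$. As $g$ is proper, the image of this arc has length at least $r$. By the Cauchy--Schwarz inequality,
$$r^2\le2\pi\rho\int_{S_\rho\cap U}|Dg|^2,$$
where the integral is with respect to spherical length. Dividing by $2\pi\rho$ and integrating in $\rho$, we get
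$$\frac{r^2}{2\pi}\log\frac{u}{2t}\le\iint_U|Dg|^2\le N\cdot\mathrm{area}(D(y,2r))\le4\pi Nr^2.$$
Thus $t\ge\theta u$.
\end{proof}

\section{Chains for rational maps}\label{sec:chain}

No assumption on derivatives or on recurrence is made in this section.

\subsection{Omitted sets and regular chains}
An \emph{omitted set} is a closed set $E\subset\RS$, possibly empty, such that $f(E)\subset E$ and $f(c)\in E$ for every critical point $c\in F(f)$. Fix such a set. A critical point $c$ is \emph{free} if $f(c)\notin E$. Free critical points lie in $J(f)$, and all critical values of all iterates of $f$ lie in $E\cup J(f)$. Set
$$N:=\prod_{c\ \text{free}}\deg_cf\le2^{2d-2},\qquad\theta:=\theta(N),\qquad\eta:=\theta/8.$$

Let $h(x):=\min\{1,\sigma(x,E)\}$, with $h\equiv1$ if $E=\emptyset$. This function is $1$-Lipschitz. For $x\notin E$ and $0<s\le1/2$, the disk
$$B_s(x):=D(x,s\,h(x))$$
is disjoint from $E$. If $f^n(z)\notin E$, we write $B^n_s(z)$ for the component of $f^{-n}(B_s(f^n(z)))$ that contains $z$.

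\begin{definition}
A \emph{chain} of length $n\ge0$ is a sequence of domains $(W_0,\dots,W_n)$ in which $W_k$ is a component of $f^{-1}(W_{k+1})$ for each $k<n$. It is an \emph{$s$-chain} if $W_n=B_s(x)$ for some $x\notin E$ and $W_n$ meets $J(f)$. An $s$-chain is \emph{regular} if $\diam W_k<\delta$ for all $k$ and no critical point belongs to $W_k$ for two different indices $k\in\{0,\dots,n\}$. Otherwise it is \emph{irregular}.
\end{definition}

In an $s$-chain we have $f(W_k)=W_{k+1}$, and every member meets $J(f)$ and avoids $E$. In particular, a critical point in $W_k$ with $k<n$ is free. Every tail $(W_k,\dots,W_n)$ is again an $s$-chain, and tails of regular $s$-chains are regular.

By Lemma \ref{lem:onestep}, the members of a regular $s$-chain are simply connected and $f^n:W_0\to W_n$ has degree at most $N$. The same is true for any chain $(W_0',\dots,W_n')$ that ends in a disk and satisfies $W_k'\subset W_k$ for all $k$. The complement of each of these domains has diameter $\pi$.

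If $z\in J(f)$ and $f^n(z)\notin E$, the domains $B_s^{n-k}(f^k(z))$, $0\le k\le n$, form an $s$-chain. We call it the $s$-chain of length $n$ \emph{centered at} $z$.

\begin{lemma}\label{lem:centered}
Suppose that the $s$-chain of length $n$ centered at $z$ is regular. Let $0<s'\le s/2$ and $V:=B^n_{s'}(z)$. Then
\begin{enumerate}
\item $D(w,\theta\diam V)\subset B^n_{2s'}(z)$ for every $w\in V$; and
\item $D(z,\eta\diam V)\subset B^n_{s'/2}(z)\subset V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) is Lemma \ref{lem:degree}. It shows that $f^n$ maps $D(z,\theta\diam V)$ into $B_{2s'}(f^n(z))$. By Lemma \ref{lem:schwarz}(1), the disk with one eighth of this radius is mapped into $B_{s'/2}(f^n(z))$, which gives (2).
\end{proof}

\subsection{Comparison of diameters}
In the next statement the point $z$ may be arbitrarily close to $\partial W_0$, and nothing is assumed about pullbacks of disks larger than the disks $B_s(x)$.

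\begin{proposition}\label{prop:compare}
There exists $H\ge1$, depending only on $N$, with the following property. Suppose that all $s$-chains of length $n$ are regular. Then for every $s$-chain $(W_0,\dots,W_n)$ and every $z\in W_0$,
$$\diam W_0\le H\diam B^n_{s/2}(z).$$
\end{proposition}
\begin{proof}
Write $g:=f^n$ and $W_n=D(x,R)$, where $R=s\,h(x)$. Since $h$ is $1$-Lipschitz and $s\le1/2$, the radius of $B_s(y)$ lies between $R/2$ and $3R/2$ for every $y\in W_n$. For $z\in W_0$, put
$$u(z):=\min\{\delta,\ \diam B^n_{s/2}(z)\}.$$

We first check that $B^n_s(z)$ is simply connected, that $g$ has degree at most $N$ on it, and that its complement has diameter at least $\delta$. If $B_s(g(z))$ meets $J(f)$, this holds because $B_s^n(z)$ is the first member of an $s$-chain of length $n$. If not, then $B_s(g(z))$ avoids $E\cup J(f)$ and so contains no critical value of $g$. In that case $g$ is conformal on $B_s^n(z)$, and the complement of $B_s^n(z)$ contains $J(f)$.

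Lemma \ref{lem:degree} now gives $D(z,\theta u(z))\subset B^n_s(z)$. So, by Lemma \ref{lem:schwarz}(1),
\begin{equation}\label{equ:smalldisk}
g\big(D(z,\theta u(z)/24)\big)\subset D(g(z),R/8)\quad\text{for all }z\in W_0.
\end{equation}

Cover $W_n$ by at most $K$ disks of radius $R/16$, where $K$ is an absolute constant. Their intersections with $W_n$ are convex, hence connected. The preimage in $W_0$ of each such intersection has at most $N$ components, which we call \emph{cells}. Thus $W_0$ is the union of at most $KN$ open cells.

Let $z$ and $z'$ lie in the same cell $P$. Then $g(P)\subset D(g(z'),R/8)$. By \eqref{equ:smalldisk}, the connected set $P\cup D(z,\theta u(z)/24)$ is mapped into $D(g(z'),R/4)\subset B_{s/2}(g(z'))$. It is therefore contained in $B^n_{s/2}(z')$. Since also $\diam P\le\diam W_0<\delta$, we obtain
\begin{equation}\label{equ:harnack}
u(z)\le\frac{24}{\theta}\,u(z')\quad\text{and}\quad\diam P\le u(z').
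\end{equation}

Now fix $z\in W_0$. As $W_0$ is connected, any cell can be reached from $z$ through a sequence of at most $KN$ cells in which consecutive cells intersect. By \eqref{equ:harnack}, every cell has diameter at most $(24/\theta)^{KN}u(z)$. The diameter of $W_0$ is at most the sum of the diameters of the cells, so we can take $H:=KN(24/\theta)^{KN}$.
\end{proof}

\begin{corollary}\label{cor:small}
For every $\varepsilon>0$ there exists $0<s_\varepsilon\le1/2$ such that the following holds for all $0<s\le s_\varepsilon$ and all $m\ge0$. If all $s$-chains of length less than $m$ are regular, then every member of every $s$-chain of length at most $m$ has diameter less than $\varepsilon$.
\end{corollary}
\begin{proof}
Since $f$ is a finite branched covering, there is $0<\varepsilon'\le\varepsilon$ such that each component of the preimage of a domain of diameter less than $\varepsilon'$ has diameter less than $\varepsilon$. By Lemma \ref{lem:nocollapse}, we can choose $s_\varepsilon<\varepsilon'/2$ such that
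\begin{equation}\label{equ:seps}
\diam f^n\big(D(z,\theta\varepsilon'/H)\big)>2s_\varepsilon\quad\text{for all }z\in J(f)\text{ and }n\ge0.
\end{equation}
The case $m=0$ is then clear.

Let $(W_0,\dots,W_n)$ be an $s$-chain with $n<m$, and pick $z\in W_0\cap J(f)$. By Proposition \ref{prop:compare} and Lemma \ref{lem:centered}(1), the disk $D(z,\theta\diam W_0/H)$ lies in $B_s^n(z)$. Its image under $f^n$ thus has diameter at most $2s$, and \eqref{equ:seps} forces $\diam W_0<\varepsilon'$. Passing to tails, the same bound holds for all members of $s$-chains of length less than $m$. The choice of $\varepsilon'$ takes care of the first member of an $s$-chain of length $m$.
\end{proof}

\subsection{Shortest irregular chains}

\begin{proposition}\label{prop:first}
Let $0<\varepsilon<\delta$ and $0<s\le s_\varepsilon$. Suppose that there is an irregular $s$-chain. Then there exist a free critical point $c$ and integers $1\le q\le m$ with $f^m(c)\notin E$ such that the domains
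\begin{equation}\label{equ:UV}
U_k:=B_s^{m-k}(f^k(c))\quad\text{and}\quad V_k:=B_{s/2}^{m-k}(f^k(c)),\qquad1\le k\le m,
\end{equation}
have the following properties.
\begin{enumerate}
\item The $s$-chain $(U_1,\dots,U_m)$ is regular, and $\diam U_k<\varepsilon$ for all $k$.
\item $\sigma(f^q(c),c)<\varepsilon$ and $\sigma(f^q(c),c)\le H\diam V_q$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(W_0,\dots,W_m)$ be an irregular $s$-chain of minimal length. By Corollary \ref{cor:small}, its members have diameter less than $\varepsilon<\delta$. So some critical point $c$ belongs to two of them. Since the tail $(W_1,\dots,W_m)$ is regular, we have $c\in W_0\cap W_q$ for some $1\le q\le m$. In particular, $c$ is free and $f^m(c)\in J(f)\setminus E$.

The $s$-chain $(U_1,\dots,U_m)$ has length $m-1$, so (1) follows from the minimality of $m$ and Corollary \ref{cor:small}. Both $c$ and $f^q(c)$ lie in $W_q$, hence $\sigma(f^q(c),c)\le\diam W_q<\varepsilon$. Finally, Proposition \ref{prop:compare} applies to the tail $(W_q,\dots,W_m)$, whose length is less than $m$, and to the point $z=f^q(c)$. It gives $\diam W_q\le H\diam V_q$.
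\end{proof}

\section{Derivatives and diameters}\label{sec:der}

We keep the notation of Section \ref{sec:chain}. Along a regular chain, the growth of the diameters is governed by the derivatives at the critical values that the chain contains.

\begin{proposition}\label{prop:ratio}
For every $M\ge1$ there exists $C\ge1$, depending only on $f$, $N$ and $M$, with the following property. Let $c\in\Crit(f)\cap J(f)$ and $1\le q\le m$, with $f^m(c)\notin E$, and define $U_k$ and $V_k$ by \eqref{equ:UV}. Suppose that the $s$-chain $(U_1,\dots,U_m)$ is regular. Suppose also that
$$\sup_{n\ge0}|Df^n(f(c'))|\le M$$
for $c'=c$ and for every critical point $c'\in U_1\cup\dots\cup U_{q-1}$. Then
$$\diam V_q\le C\diam V_1.$$
\end{proposition}
\begin{proof}
For $j\ge1$, put $V_{k,j}:=B^{m-k}_{s/2^j}(f^k(c))$, so that $V_{k,1}=V_k$. By Lemma \ref{lem:centered}(2),
\begin{equation}\label{equ:halving}
\diam V_{k,j+1}\ge\eta\diam V_{k,j}\quad\text{for all }j\ge1.
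\end{equation}
Let $I_j$ be the set of indices $1\le k<q$ for which $V_{k,j}$ contains a critical point. These sets decrease with $j$, and by regularity $I_1$ has at most $2d-2$ elements. Hence $I_j=I_{j-1}$ for some $2\le j\le2d$. Fix this $j$.

Write $I_j=\{k_1<\dots<k_p\}$, where $0\le p\le2d-2$, and let $c_i$ be the critical point in $V_{k_i,j}$. Set also $k_0:=0$, $c_0:=c$ and $k_{p+1}:=q$.

Fix $0\le i\le p$, and put $a:=k_i+1$, $b:=k_{i+1}$ and $v:=f(c_i)\in V_{a,j}$. No index $a\le k<b$ belongs to $I_{j-1}$. So, by Lemma \ref{lem:onestep}, the map
$$f^{b-a}:V_{a,j-1}\to V_{b,j-1}$$
is conformal. Since $f^{b-a}(v)\in V_{b,j}$, Lemma \ref{lem:centered}(1) shows that its inverse is defined on the disk $D(f^{b-a}(v),\theta\diam V_{b,j})$. This inverse takes its values in $D(v,\diam V_{a,j-1})$. By Lemma \ref{lem:schwarz}(1),
$$\frac1M\le\frac{1}{|Df^{b-a}(v)|}\le\frac{2\diam V_{a,j-1}}{\theta\diam V_{b,j}}.$$
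Together with \eqref{equ:halving}, this gives
\begin{equation}\label{equ:block}
\diam V_{k_{i+1},j}\le\frac{2M}{\theta\eta}\diam V_{k_i+1,j}\quad\text{for }0\le i\le p.
\end{equation}

At the critical steps we use $\diam V_{k_i+1,j}\le L\diam V_{k_i,j}$, for $1\le i\le p$. Combining these inequalities with \eqref{equ:block} and \eqref{equ:halving}, we conclude that
$$\diam V_q\le\eta^{-2d}\diam V_{q,j}\le\eta^{-2d}\Big(\frac{2ML}{\theta\eta}\Big)^{2d-1}\diam V_{1,j}.$$
Since $V_{1,j}\subset V_1$, the proposition follows.
\end{proof}

\section{Unboundedness of derivatives}\label{sec:proof1}

As in Corollary \ref{cor:mane}, let $\mathcal{A}$ be the set of recurrent critical points in $J(f)$ with unbounded derivatives. In this section the omitted set is
$$E:=\bigcup_{c\in\mathcal{A}}O(c)\ \cup\bigcup_{c\in\Crit(f)\cap F(f)}O(c).$$
By Lemma \ref{lem:facts}(3),
\begin{equation}\label{equ:EJ}
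E\cap J(f)\subset\Omega(f)\cup\bigcup_{c\in\mathcal{A}}\omega(c).
\end{equation}

\begin{proposition}\label{prop:regular}
For this omitted set and all sufficiently small $s>0$, every $s$-chain is regular.
\end{proposition}
\begin{proof}
A free critical point lies in $J(f)\setminus\mathcal{A}$. Hence there is $M\ge1$ such that $|Df^n(f(c'))|\le M$ for all $n\ge0$ and all free recurrent critical points $c'$. Let $C$ be the constant of Proposition \ref{prop:ratio} for this $M$. Choose $0<\varepsilon<\delta$ so small that
\begin{equation}\label{equ:eps1}
\varepsilon<\frac{\eta}{L(H+1)^2C^2},
\end{equation}
and that for all critical points $c_1$ and $c_2$, not necessarily distinct,
\begin{equation}\label{equ:eps2}
\sigma(c_2,O(c_1))<2\varepsilon\quad\text{implies}\quad c_2\in O(c_1).
\end{equation}
The latter is possible because $\Crit(f)$ is finite and the sets $O(c_1)$ are closed.

Let $s\le s_\varepsilon$ and suppose that some $s$-chain is irregular. Take $c$, $q$, $m$, $U_k$ and $V_k$ from Proposition \ref{prop:first}.

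We first verify the hypothesis of Proposition \ref{prop:ratio}. Since $\sigma(f^q(c),c)<\varepsilon$, condition \eqref{equ:eps2} gives $c\in O(c)$, so the free critical point $c$ is recurrent. Now let $c'\in U_k$ be a critical point, with $1\le k<q$. It is free. Moreover $\sigma(f^k(c),c')<\varepsilon$, and $\sigma(f^{q-k}(c'),c)<2\varepsilon$ because $f^{q-k}(c')\in U_q$. By \eqref{equ:eps2}, we have $c'\in O(c)$ and $c\in O(c')$. As $O(c')$ is closed and forward invariant, it follows that $c'\in O(c)\subset O(c')$. Thus $c'$ is recurrent too.

Put $a:=\diam V_1<\varepsilon$. Proposition \ref{prop:ratio} gives $\diam V_q\le Ca$. By Proposition \ref{prop:first}(2), every point of $V_q$ is then within distance $(H+1)Ca$ of $c$.

On the other hand, $D(f(c),\eta a)\subset V_1$ by Lemma \ref{lem:centered}(2). Set $\rho:=\sqrt{\eta a/L}<1$. By \eqref{equ:square} we have $f(D(c,\rho))\subset V_1$, and by \eqref{equ:eps1} we have $(H+1)Ca<\rho$. Therefore
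$$f^q(D(c,\rho))\subset V_q\subset D(c,\rho).$$
By Lemma \ref{lem:facts}(2), this contradicts $c\in J(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Suppose that $c\notin E$, and let $s$ be as in Proposition \ref{prop:regular}. Since $c$ is recurrent, $f^m(c)\in B_s(c)$ for some $m\ge1$. Pulling $B_s(c)$ back along $c,f(c),\dots,f^m(c)$ gives an $s$-chain whose first and last members both contain $c$. This contradicts Proposition \ref{prop:regular}. Hence $c\in E\cap J(f)$. Since $c$ is not periodic, \eqref{equ:EJ} shows that $c\in\omega(c')$ for some $c'\in\mathcal{A}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (2). A critical point in $F(f)$ has bounded derivatives by Lemma \ref{lem:facts}(3). A critical point in $J(f)$ lands on a parabolic cycle by Lemma \ref{lem:facts}(5), so it has bounded derivatives as well.

Now assume (1). Then $\mathcal{A}=\emptyset$, so $E\cap J(f)\subset\Omega(f)$. Let $M\ge1$ bound the derivatives of all iterates at all critical values, and let $C$ be the corresponding constant of Proposition \ref{prop:ratio}. Fix $s$ as in Proposition \ref{prop:regular}.

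We claim that $\omega(c)\subset E$ for every critical point $c\in J(f)$. If not, there is $h_0>0$ such that $h(f^m(c))\ge h_0$ for infinitely many $m$. For such an $m$, define $U_k$ and $V_k$ by \eqref{equ:UV}. The $s$-chain $(U_1,\dots,U_m)$ is regular, so Proposition \ref{prop:ratio} with $q=m$ gives
$$s\,h_0\le\diam V_m\le C\diam V_1.$$
By Lemma \ref{lem:centered}(1), the disk $D:=D(f(c),\theta sh_0/C)$, which does not depend on $m$, is contained in $U_1$. Hence
$$\diam f^{m-1}(D)\le\diam U_m<\delta<\diam J(f)$$
for infinitely many $m$. This contradicts Lemma \ref{lem:facts}(1) and proves the claim.

So for each critical point $c\in J(f)$, the set $\omega(c)$ is contained in the finite set $\Omega(f)$. A finite $\omega$-limit set is a single cycle. Thus the orbit of $c$ converges to a parabolic cycle, and it lands there by Lemma \ref{lem:facts}(5).

It follows that $\bigcup_{c\in\Crit(f)}O(c)$ meets $J(f)$ in a finite set. By Lemma \ref{lem:facts}(4), $f$ has no Siegel disks and no Herman rings. By Lemma \ref{lem:facts}(3), every critical point in $F(f)$ then lies in an attracting or a parabolic basin. This proves (2).
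\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
It is clear that (1) implies (2) and that (2) implies (3). Assume (3). By Theorem \ref{thm:main}, it suffices to exclude parabolic cycles.

Suppose that there is one. Its basin contains a critical point. Replacing this point by the last critical point on its orbit, we find a critical value $v$ in the basin with $Df^n(v)\ne0$ for all $n$. Let $\zeta$ be a local coordinate at a point of the cycle, let $\nu\ge1$ be the number of attracting petals there, and let $f^p$ be an iterate fixing each of them.

An attracting Fatou coordinate $\Phi$ satisfies $\Phi\circ f^p=\Phi+1$. Along an orbit in the petal, $|\Phi|$ is comparable to $|\zeta|^{-\nu}$ and $|\Phi'|$ is comparable to $|\zeta|^{-\nu-1}$. Differentiating $\Phi\circ f^{pn}=\Phi+n$, we see that $|Df^n(v)|$ is comparable to $n^{-1-1/\nu}\ge n^{-2}$. This contradicts (3).
\end{proof}

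\begin{proof}[Proof of Corollary \ref{cor:unique}]
All critical points other than $c$ have bounded derivatives by Lemma \ref{lem:facts}(3). If $c$ had bounded derivatives too, it would land on a parabolic cycle by Theorem \ref{thm:main} and Lemma \ref{lem:facts}(5). For the last assertion, note that if $\lambda$ lies in the Julia set of $z^d+\lambda$, then there is no parabolic cycle, since its basin would contain the critical point $0$. If $\lambda$ lies in the Fatou set, Lemma \ref{lem:facts}(3) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mane}]
In (1), we have $x\notin E$ by \eqref{equ:EJ}. By Proposition \ref{prop:regular} and Corollary \ref{cor:small}, we can take $B:=B_s(x)$ for any sufficiently small $s$.

For (2), let $X$ be a Cremer point or a boundary component of a Siegel disk or a Herman ring. By Ma\~n\'e's theorem \cite{Mane93}, \cite{Shishikura00}, there is a recurrent critical point $c$ with $X\subset\omega(c)$. Since $X\not\subset\Omega(f)$, Lemma \ref{lem:facts}(3) shows that $c\in J(f)$. Theorem \ref{thm:rec} gives $c'\in\mathcal{A}$ with $c\in\omega(c')$, and then $X\subset\omega(c)\subset\omega(c')$.
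\end{proof}

\section{Lower bound at close returns}\label{sec:proof2}

We now omit the orbits of all critical points but one.

\begin{proof}[Proof of Theorem \ref{thm:return}]
Let $E$ be the union of the sets $O(c')$ over the critical points $c'\ne c$. This is an omitted set, and $c\notin E$ by assumption. Also $v:=f(c)\notin E$, since otherwise $c\in O(c)\subset E$. So $c$ is the only free critical point. Hence $N=\ell$, and the constants $\eta$ and $H$ depend only on $\ell$. We prove the theorem with
$$\kappa:=\frac{\eta^2}{2^{\ell+3}H}.$$

There is $\alpha>0$ such that $\sigma(f(z),v)\sim\alpha\,\sigma(z,c)^\ell$ and $|Df(z)|\sim\ell\alpha\,\sigma(z,c)^{\ell-1}$ as $z\to c$. Let $0<\varepsilon<\delta$ be any number so small that
\begin{equation}\label{equ:local}
\sigma(f(z),v)\le2\alpha\,\sigma(z,c)^\ell\quad\text{and}\quad|Df(z)|\ge\alpha\,\sigma(z,c)^{\ell-1}\quad\text{on }D(c,2\varepsilon),
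\end{equation}
and let $s:=s_\varepsilon$. As in the proof of Theorem \ref{thm:rec}, the recurrence of $c$ provides an irregular $s$-chain. Take $q$, $m$, $U_k$ and $V_k$ from Proposition \ref{prop:first}; the critical point there is necessarily $c$.

If $c\in V_k$ for some $1\le k<q$, replace $q$ by the smallest such $k$. Proposition \ref{prop:first}(2) remains true, because then $\sigma(f^k(c),c)\le\diam V_k<\varepsilon$. We may therefore assume that $V_1,\dots,V_{q-1}$ contain no critical point, so that $f^{q-1}:V_1\to V_q$ is conformal. Put
$$t:=\sigma(f^q(c),c),\qquad a:=\diam V_1,\qquad\Lambda:=|Df^{q-1}(v)|,\qquad b:=2^{\ell+1}\alpha t^\ell.$$
Then $0<t<\varepsilon$. By Lemma \ref{lem:centered}(2),
\begin{equation}\label{equ:inner}
D(v,\eta a)\subset V_1\quad\text{and}\quad D(f^q(c),\eta\diam V_q)\subset V_q.
\end{equation}
Since $\eta\diam V_q\ge\eta t/H\ge\kappa t$, the map $f^{q-1}$ sends a neighborhood of $v$ conformally onto $D(f^q(c),\kappa t)$.

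Apply Lemma \ref{lem:schwarz}(1) to the inverse of $f^{q-1}$ on the second disk in \eqref{equ:inner}. This gives $\diam V_q\le2\Lambda a/\eta$, and hence
\begin{equation}\label{equ:t}
t\le\frac{2H}{\eta}\Lambda a.
\end{equation}
We claim that
\begin{equation}\label{equ:tb}
t\le\frac{4H}{\eta^2}\Lambda b.
\end{equation}
If $b\ge\eta a/2$, this follows from \eqref{equ:t}. Suppose that $b<\eta a/2$. By \eqref{equ:local}, we have $f(D(c,2t))\subset D(v,b)$. Applying Lemma \ref{lem:schwarz}(2) to $f^{q-1}$ on the first disk in \eqref{equ:inner}, we get
$$f^q(D(c,2t))\subset D(f^q(c),8\Lambda b)\subset D(c,t+8\Lambda b).$$
Since $c\in J(f)$, Lemma \ref{lem:facts}(2) forces $t<8\Lambda b$. So \eqref{equ:tb} holds in this case too.

From \eqref{equ:local} and \eqref{equ:tb}, we obtain
$$|Df^q(v)|=\Lambda\,|Df(f^q(c))|\ge\Lambda\alpha t^{\ell-1}=\frac{\Lambda b}{2^{\ell+1}t}\ge\kappa.$$
Letting $\varepsilon$ run through a sequence that tends to $0$, we get integers $q_j$ with the required properties and with $f^{q_j}(c)\to c$. They tend to infinity because $c$ is not periodic.
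\end{proof}

\section{Examples}\label{sec:ex}

The first example shows that Theorem \ref{thm:main} does not hold for each critical point separately, and that the exception in Corollary \ref{cor:unique} does occur.

\begin{example}\label{ex:cubic}
Let $f(z)=\mu z(1-z)^2$ with $|\mu|=1$. Its finite critical points are $1$ and $1/3$. The point $1$ is mapped to the fixed point $0$, whose multiplier is $\mu$. Thus $|Df^n(f(1))|=1$ for all $n$.

If $\mu=1$, the parabolic basin of $0$ must contain $1/3$. Then $1$ is the only critical point in $J(f)$, and all critical points have bounded derivatives.

By Cremer's theorem \cite[Section 11]{Milnor06}, we can also choose $\mu$ so that $0$ is a Cremer point. Then the Julia critical point $1$ has bounded derivatives, although it converges to neither an attracting nor a parabolic cycle. By Corollary \ref{cor:mane}(2), the point $1/3$ is recurrent, has unbounded derivatives, and accumulates at $0$. Theorem \ref{thm:return} applies to it, even though the closures of the two finite critical orbits intersect.
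\end{example}

The second example shows that Corollary \ref{cor:unique} admits no rate, even for the running maximum of the derivatives.

\begin{example}\label{ex:rate}
Let $f_\lambda(z)=z^2+\lambda$, let $\mathcal{M}$ be the Mandelbrot set, and let $(b_n)$ be any sequence of positive numbers tending to infinity. For $j\ge1$, let $G_j$ be the set of $\lambda\in\partial\mathcal{M}$ for which there is $n\ge j$ with
$$|Df_\lambda^n(\lambda)|<\frac1j\quad\text{and}\quad\max_{k\le n}|Df_\lambda^k(\lambda)|<\frac{b_n}{j}.$$
Each $G_j$ is open in $\partial\mathcal{M}$. It contains every parameter with a parabolic cycle, because $|Df^n_\lambda(\lambda)|\to0$ for such a parameter. The parabolic parameters form a countable dense subset of the perfect set $\partial\mathcal{M}$, see \cite{Douady84}. By the Baire category theorem, the nonparabolic parameters in $\bigcap_jG_j$ form a residual subset of $\partial\mathcal{M}$.

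For any parameter $\lambda$ in this subset, the critical orbit is bounded and there is no attracting or parabolic cycle in $\mathbb{C}$. Hence, by Theorem \ref{thm:main},
$$\limsup_{n\to\infty}|Df_\lambda^n(\lambda)|=\infty,$$
whereas
$$\liminf_{n\to\infty}|Df_\lambda^n(\lambda)|=0\quad\text{and}\quad\liminf_{n\to\infty}\frac{1}{b_n}\max_{k\le n}|Df_\lambda^k(\lambda)|=0.$$
\end{example}

\begin{thebibliography}{99}

\bibitem{Cabrera17}
C. Cabrera, P. Makienko, and A. Poirier, \emph{On the Abel--N\"orlund--Voronoi summability and instability of rational maps}, arXiv:1702.03972.

\bibitem{Carleson94}
L. Carleson, P. W. Jones, and J.-C. Yoccoz, \emph{Julia and John}, Bol. Soc. Brasil. Mat. (N.S.), 25 (1994), pp. 1--30.

\bibitem{Douady84}
A. Douady and J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes I, II}, Publications Math\'ematiques d'Orsay, 1984--1985.

\bibitem{Levin16}
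G. Levin, F. Przytycki, and W. Shen, \emph{The Lyapunov exponent of holomorphic maps}, Invent. Math., 205 (2016), pp. 363--382.

\bibitem{Makienko08}
P. Makienko, \emph{Remarks on the dynamic of the Ruelle operator and invariant differentials}, arXiv:0804.4637.

\bibitem{Makienko26}
P. Makienko and C. Cabrera, \emph{On automorphic measures, Lyapunov exponents and instability of rational maps}, arXiv:2606.10007.

\bibitem{Mane93}
R. Ma\~n\'e, \emph{On a theorem of Fatou}, Bol. Soc. Brasil. Mat. (N.S.), 24 (1993), pp. 1--11.

\bibitem{Milnor06}
J. Milnor, \emph{Dynamics in one complex variable}, third ed., Annals of Mathematics Studies 160, Princeton University Press, 2006.

\bibitem{Nie22}
H. Nie, \emph{Nonarchimedean Lyapunov exponents of polynomials}, arXiv:2202.13550.

\bibitem{Nowicki98}
T. Nowicki and D. Sands, \emph{Non-uniform hyperbolicity and universal bounds for S-unimodal maps}, Invent. Math., 132 (1998), pp. 633--680.

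\bibitem{Przytycki93}
F. Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc., 119 (1993), pp. 309--317.

\bibitem{Przytycki98}
F. Przytycki and S. Rohde, \emph{Porosity of Collet--Eckmann Julia sets}, Fund. Math., 155 (1998), pp. 189--199.

\bibitem{Shishikura00}
M. Shishikura and Tan Lei, \emph{An alternative proof of Ma\~n\'e's theorem on non-expanding Julia sets}, in The Mandelbrot set, theme and variations, London Math. Soc. Lecture Note Ser. 274, Cambridge University Press, 2000, pp. 265--279.

\bibitem{Sullivan85}
D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics. I. Solution of the Fatou--Julia problem on wandering domains}, Ann. of Math. (2), 122 (1985), pp. 401--418.

\bibitem{Weinstein20}
I. O. Weinstein, \emph{On the pointwise Lyapunov exponent of holomorphic maps}, arXiv:2008.09792.

\end{thebibliography}
\end{document}
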